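\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\vph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cyl}{g_{\mathrm{cyl}}}
\newcommand{\gs}{g_{S^2}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Jac}{Jac}

\title{\sc nonuniqueness of complete ricci flows\\ in dimension four}
\author{Claude}
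\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a surface, a complete Ricci flow is determined by its initial metric, without any curvature assumption. We show that this fails in dimension four, and hence in all higher dimensions. There is a smooth complete metric on $\R^2\times S^2$ from which two smooth complete Ricci flows emerge. One has bounded curvature at every positive time, and the other never does.
\end{abstract}

A Ricci flow $(M,g(t))$, $t\in[0,T]$, is called \emph{complete} if it is smooth on $M\times[0,T]$ and every $g(t)$ is a complete metric. No curvature bound is assumed. The uniqueness problem asks whether two complete Ricci flows with the same initial metric must agree.

Topping \cite{Tuniq} proved that on surfaces they must, even if completeness is required only for $t>0$. His construction of nontrivial breathers \cite{Tbr} is an application of that theorem. In higher dimensions, uniqueness is known when both flows have bounded curvature \cite{CZ,Kot}, and more generally when both satisfy $|\Rm|\le C/t$ \cite{Lee}. For special initial metrics no hypothesis on the flows is needed \cite{Chen,HP}. Uniqueness is known to fail if a flow may become incomplete \cite{Trev}, or if it starts from a singular cone \cite{AK,DOS}; see \cite{TICM} for background. We know of no counterexample in the literature with smooth initial data and complete flows. In this paper we build one in dimension four.

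\begin{thm}\label{main}
There exist two smooth complete Ricci flows $g^-(t)$ and $g^+(t)$ on $\R^2\times S^2$, for $t\in[0,1]$, with $g^-(0)=g^+(0)$, such that for every $t\in(0,1]$ the curvature of $g^-(t)$ is bounded and the curvature of $g^+(t)$ is unbounded. In particular, $g^-(t)$ and $g^+(t)$ are not isometric for any $t>0$.
\end{thm}

Taking products with $\R^{n-4}$ gives counterexamples in every dimension $n\ge4$.

The construction starts from the contrast between the flat plane, which is static, and the punctured plane, whose complete flow has a cusp that emits area. We put these two behaviours on one manifold by closing off the cusp, very far down, with the tip of a tiny Euclidean Schwarzschild metric. That metric is Ricci-flat but unstable \cite{GPY,Tak}. If the tip is balanced, it stays in place and the plane behaves as though it were punctured. If it is pushed slightly in the right direction, it retracts at high speed and consumes the cusp, and the plane behaves as though nothing had been there. The balance is so delicate that it can be decided by whether there is a cusp at a second, distant point. We close off that cusp with a much smaller tip, and continue. In the limit the decision is taken at spatial infinity.

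The growth of a perturbed Schwarzschild black hole under Ricci flow was observed numerically by Headrick and Wiseman \cite{HW}. Contracting cusps and thin retracting cigars were used to build exotic flows on surfaces in \cite{Trev,GT}.

\paragraph{Moving a cusp out to infinity.}
From now on $M=\R^2\times S^2$, and all metrics and tensors are invariant under the action of $O(3)$ on $S^2$. A metric then has the form $\ga+b^2\gs$, where $\ga$ is a metric and $b$ a positive function on the plane. We identify a subset of the plane with its product with $S^2$. Areas and the Gauss curvature $K$ refer to $\ga$, and $D_R(p)$ is a Euclidean disc, with $D_R=D_R(0)$.

A complete flow is \emph{regular} if its curvature and each derivative of its curvature are bounded on compact time intervals. Such a flow is determined by its initial metric \cite{CZ}. \emph{Bounded geometry} means these bounds together with a lower bound on the injectivity radius.

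Fix a smooth radial function $v_1$ on $\R^2\setminus\{0\}$ that is convex in $\log|x|$, vanishes for $|x|\ge1$, and satisfies $e^{v_1}=(|x|\log|x|)^{-2}$ near $0$. For $0<\rho\le\frac14$, let $e^v|dx|^2$ be the regular flow with $v(x,0)=v_1(x/\rho)$. By the maximum principle and Shi's estimates \cite{Shi}, it exists for all time, with
\begin{equation}\label{cuspcurv}
K\le0,\qquad |\na^mK|\le C_m(t+\rho^2)^{-1-m/2}.
\end{equation}
Our two model flows, for $t\in[0,1]$, are
\[
\cyl(t)=|dx|^2+(4-2t)\gs,\qquad G_\rho(t)=e^v|dx|^2+(4-2t)\gs .
\]

A \emph{fork at $p\in\R^2$} consists of a regular flow $g$ on $M$, numbers $\rho_i\to0$, and regular flows $g_i$ on $M\setminus\{p\}$, all for $t\in[0,1]$, such that:
\begin{itemize}
\item $g(0)=\cyl(0)$ on $D_2(p)$ and outside some compact set;
\item on $D_2(p)$, the metric $g_i(0)$ is $G_{\rho_i}(0)$, centred at $p$;
\item outside $D_2(p)$, the tensors $g_i(0)-g(0)$ are supported in a fixed compact set and tend smoothly to zero.
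\end{itemize}
For example, $(\cyl,G_{\rho_i})$ is a fork at $0$. The heart of the paper is that a fork can be imitated by another one located arbitrarily far away.

\begin{prop}\label{move}
Let $(g,g_i)$ be a fork at $p$, let $\Omega\subset\R^2\setminus\{p\}$ be compact, and let $\de>0$ and $m\in\mathbb N$. The following holds for all sufficiently large $i$. For every compact $\Omega'\subset\R^2\setminus\{p\}$ and every $\de'>0$, there is a fork $(g',g'_j)$ at a point $p'$, as distant as we please, such that:
\begin{enumerate}
\item[(a)] $\|g'(t)-g(t)\|_{C^m(\Omega)}\le\de$ for all $t$, and $\sup|\Rm_{g'(t)}|\le\sup|\Rm_{g(t)}|+\de$ for $t\in[\de,1]$;
\item[(b)] $\|g'_j(t)-g_i(t)\|_{C^m(\Omega')}\le\de'$ for all $t$ and $j$;
\item[(c)] at some point of $D_1(p)$ we have $|\Rm_{g'_j(t)}|>1/\de$ for all $t$ and $j$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Start with the fork $(\cyl,G_{\rho_i})$ at $p_1=0$. Given the $k$th fork $(g^k,g^k_i)$ at $p_k$, we obtain the next one from Proposition \ref{move}, with $m=k$ and with the following choices.

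Each flow in a fork is asymptotic to $\cyl$ as $|x|\to\infty$, uniformly in $t$, by Lemma \ref{tools}(i) below. So we can arrange that $\Omega_k$ contains an annulus about $0$, of width one and radius at least $k$, on which $g^k>\frac12\cyl$. Choose $\de_k$. Then choose $i$ so large that the proposition applies and $\tilde g^k:=g^k_i$ satisfies $\|\tilde g^k(0)-g^k(0)\|_{C^k(\Omega_k)}\le\de_k$. Choose $\Omega'_k\supset\Omega_k$ to contain an annulus of the same kind for $\tilde g^k$, and choose $\de'_k$. Finally, take $p_{k+1}$ outside a closed disc that contains $\Omega'_k\cup D_1(p_k)\cup D_k$, and require $\Omega_{k+1}$ to contain this disc.

Let $\de_k$ and $\de_k'$ decrease to zero fast enough. By (a) and (b), $g^k$ and $\tilde g^k$ then converge smoothly on compact subsets of $M\times[0,1]$ to Ricci flows $g^-$ and $g^+$. We can also ensure that the strict inequalities on the annuli and in (c) survive in the limit. The two flows have the same initial metric. They are complete, because a divergent curve crosses infinitely many of the annuli. For $t>0$ the curvature of $g^-(t)$ is bounded by (a), and that of $g^+(t)$ is unbounded by (c).
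\end{proof}

The rest of the paper proves Proposition \ref{move}.

\paragraph{Standard tools.}
Write $\Box=\pa_t-\Delta$. Along a Ricci flow we have $\pa_t\ga=-2K\ga+4b^{-1}\na^2b$ and
\begin{equation}\label{beq}
\Box\log b=-b^{-2},\qquad \Box|\na\log b|^2\le4b^{-2}|\na\log b|^2 .
\end{equation}
If $D$ is a fixed disc whose boundary has geodesic curvature $\kappa_g$, then Gauss--Bonnet gives
\begin{equation}\label{area}
\frac d{dt}\Area(D)=-4\pi+2\int_{\pa D}(\kappa_g+\pa_\nu\log b)+2\int_D|\na\log b|^2 .
\end{equation}

The \emph{defect} of a family of metrics $\bar g(t)$ is $E=\pa_t\bar g+2\Ric_{\bar g}$. The Ricci--DeTurck equation for $g=\bar g+h$, with reference metric $\bar g(t)$, is
\begin{equation}\label{rdt}
(\pa_t-\Delta_L)h=Q(h)-E,\qquad Q(h)=h*\na^2h+\na h*\na h+\Rm*h*h .
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian of $\bar g(t)$, and the coefficients of $Q$ depend smoothly on $h$. Integrating the DeTurck vector field, which is of size $O(|\na h|)$, turns a solution into a Ricci flow with the same initial metric. Put $L=\Delta+2\mathring R$, where $(\mathring Rh)_{ij}=R_{ikjl}h^{kl}$. The Ricci terms in $\Delta_L$ cancel against the evolution of the norm, so that
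\[
\tfrac12\pa_t|h|^2=\ip{Lh+(\pa_t-\Delta_L)h,h}+O(|E||h|^2).
\]
In collapsed regions, local parabolic estimates are always applied after lifting by the exponential map.

\begin{lem}\label{tools}
Let $t$ range over $[0,1]$.
\begin{enumerate}
\item[(i)] Suppose that a Ricci flow has bounded curvature and curvature derivatives on a relatively compact ball $B_{g(0)}(x,\Lambda)$, $\Lambda\ge1$, and that $g(0)$ is Ricci-flat or locally symmetric there. Then each derivative of $g(t)-g(0)+2t\Ric_{g(0)}$ at $x$ is bounded by $Ce^{-c\Lambda^2}$.
\item[(ii)] Suppose that complete families $\bar g_i(t)$ have uniformly bounded curvature and curvature derivatives, and that their defects tend to zero in every $C^m$. Then for large $i$ the regular flow from $\bar g_i(0)$ exists on $[0,1]$, and its difference from $\bar g_i$ tends to zero in every $C^m$.
\item[(iii)] Let $\bar g$ be a regular flow of bounded geometry, and let $\bar g(0)+h_i(0)$ be metrics of bounded geometry with $\sup|h_i(0)|\to0$. Then for large $i$, \eqref{rdt} can be solved on $[0,1]$, and $\sup t^{m/2}|\na^mh_i|\to0$ for all $m$. On any open set where $h_i(0)\to0$ smoothly, $h_i\to0$ locally smoothly up to $t=0$.
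\end{enumerate}
\end{lem}

\begin{proof}
In (i), the function $f=|\Ric|$ or $f=|\na\Rm|$ vanishes initially and satisfies $\Box f\le Cf$. Compare it with $C\exp(C\mu^2t+\mu(\tilde d-\Lambda))$, where $\tilde d$ is a smoothed distance from $x$ and $\mu=c\Lambda$, and then interpolate to control derivatives. This suffices because $\pa_t\Ric$ is a sum of contractions of $\na^2\Ric$.

Parts (ii) and (iii) are the usual stability statements. While $|h|$ is small we have
\[
(\pa_t-g^{ab}\na_a\na_b)|h|^2\le C|h|^2+C|E||h|.
\]
The maximum principle therefore keeps $h$ small, and the derivative estimates of \cite{Shi,Simon} give the rest.
\end{proof}

We also need four facts about complete flows whose curvature is bounded on compact time intervals. The first three are stated in dimension four.
\begin{itemize}
\item[(F1)] If the initial metric has bounded geometry, the flow is $\kappa$-noncollapsed on scales below $1$ on any finite time interval, for some $\kappa>0$ (\cite{P1}, \cite[Theorem 26.2]{KL}).
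\item[(F2)] If $|\Rm|\le\frac14r_0^{-2}$ on $B_{g(0)}(x_0,r_0)\times[0,r_0^2]$, and this ball initially has volume at least $r_0^4/\Lambda$, then at time $r_0^2$ the flow is $\kappa(\Lambda)$-noncollapsed on scales below $r_0$ within distance $\Lambda r_0$ of $x_0$ (\cite[8.2]{P1}, \cite[Theorem 28.2]{KL}).
\item[(F3)] If initially $B(x_0,r_0)$ has $|\Rm|\le r_0^{-2}$ and volume at least $v_0r_0^4$, then $|\Rm|(x_0,t)\le(\epsilon r_0)^{-2}$ for $t\le(\epsilon r_0)^2$, where $\epsilon=\epsilon(v_0)>0$ \cite{Lu}.
\item[(F4)] A nonflat ancient flow on a surface that has bounded curvature and is $\kappa$-noncollapsed on all scales is compact (\cite[11.3]{P1}, \cite[Corollary 40.1]{KL}).
\end{itemize}

\begin{lem}\label{noblow}
There is no sequence of complete Ricci flows on $M$, with points $(x_i,t_i)$ and $Q_i=|\Rm|(x_i,t_i)\to\infty$, having the following property. On backward parabolic neighbourhoods of $(x_i,t_i)$ of radius $\Lambda_iQ_i^{-1/2}$, where $\Lambda_i\to\infty$, the flows are uniformly noncollapsed and satisfy $|\Rm|\le4Q_i$ and $b^{-1}+|\na\log b|\le C$.
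\end{lem}

\begin{proof}
After rescaling by $Q_i$, both $b^{-1}$ and $\na\log b$ tend to zero. So does $b^{-1}\na^2b$, by Shi's estimates and interpolation. A subsequence of the base surfaces therefore converges to a flow as in (F4). But a compact surface cannot be a smooth pointed limit of copies of $\R^2$.
\end{proof}

The next lemma measures the area emitted by a cusp.

\begin{lem}\label{cusp}
The function $v$ is nonnegative, nondecreasing in $t$ and nonincreasing in $|x|$. For $t\le1$, with constants independent of $\rho$, its derivatives are bounded on $\{|x|\ge1\}$, and
\begin{align}
|\na^mv|&\le C_me^{\mu^2t-\mu(|x|-2)}\qquad\text{for }|x|\ge2,\ \mu\ge0,\label{vup}\\
v&\ge e^{-(|x|+C)^2/4t}.\label{vlow}
\end{align}
\end{lem}

\begin{proof}
We have $v_t=e^{-v}\Delta v=-2K\ge0$, so $v\ge0$ and $v_t\le\Delta v$. Comparison with expanding Poincar\'e metrics on discs of radius $\frac14$ bounds $v$ on $\{|x|\ge\frac12\}$, and parabolic regularity then bounds its derivatives. The barrier $Ce^{\mu^2t-\mu(|x|-1)}$ and linear interior estimates give \eqref{vup}. Since $v$ is convex in $\log|x|$ and tends to zero at infinity, it is nonincreasing in $|x|$.

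For $t_0\le1$ and $\epsilon>0$, the function
\[
\frac{2t|x|^{\epsilon}}{|x|^2\log^2(e^2\sqrt{t_0}/|x|)},\qquad 0<|x|\le\sqrt{t_0},\quad t\le t_0,
\]
is a subsolution of $U_t=\Delta\log U$. It lies below $e^v$ at $t=0$, near $x=0$, and where $|x|=\sqrt{t_0}$. Letting $\epsilon\to0$, we find that $v(x,t_0)\ge1$ for $|x|\le c\sqrt{t_0}$.

For $\de\le\frac12$, the function $\min(v,\de)$ is a supersolution of $\pa_t-e^{-\de}\Delta$ on the whole plane. Comparison with the heat kernel from time $t_0=\de t$ gives
\[
v(x,t)\ge c\de^2\exp\big(-(1+C\de)(|x|+1)^2/4t\big).
\]
Taking $\de=1/(|x|+2)$ gives \eqref{vlow}.
\end{proof}

\paragraph{The Schwarzschild metric.}
A rotationally symmetric metric on $M$ can be written $ds^2+a^2d\theta^2+b^2\gs$, where $s$ is the distance from the \emph{tip} $\{s=0\}$. Put $z=1-a^2$. The Euclidean Schwarzschild metric $S$ is given by
\[
a_s=z^2,\qquad b=\frac1{2z},\qquad b_s=a .
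\]
It is Ricci-flat, and $a\to1$ as $s\to\infty$. The base and fibre planes have curvature $4z^3$, and the mixed planes have curvature $-2z^3$. Its unstable mode was found in \cite{GPY}. We need to know that it is the only one, and we need its sign.

\begin{lem}\label{spec}
On invariant symmetric $2$-tensors in $L^2(M,S)$, the positive spectrum of $L$ consists of one simple eigenvalue $\la$. A unit eigentensor $\vph$ is rotationally symmetric, trace-free and exponentially decaying. Its sign can be chosen so that
\[
-\tr_\ga\vph\ge c|\vph|\qquad\text{and}\qquad-\tr_\ga\vph\ge ce^{-Cs}.
\]
\end{lem}

\begin{proof}
On the trace part $L=\Delta\le0$. A trace-free tensor has the form $h=k(b^2\gs-\ga)+Z$, where $Z$ is a trace-free tensor on the base. With $\na^\ga$ the connection of the base,
\begin{equation}\label{form}
\int\ip{Lh,h}=\int-4|\na k|^2+64z^3k^2-|\na^\ga Z|^2-8z^3|Z|^2-4\big|(Z-2k)\na\log b\big|^2 .
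\end{equation}
This is at most four times the quadratic form of $\Delta+16z^3$ evaluated on $k$.

On functions of $a$ we have $\Delta=a^{-2}z^4(a\pa_a)^2$. Hence $z(1-3a^2)$ lies in the kernel of $\Delta+16z^3$, and so the form is nonpositive on radial functions that vanish where $a^2=\frac13$. It is also nonpositive on functions with mean zero on each circle. Indeed, on these $-\pa_\theta^2\ge1$, and the function $f=az^2$ satisfies
\[
(\Delta+16z^3-a^{-2})f=a^{-2}\big[z^2(1-2a^2+9a^4)-1\big]f\le0,
\]
because $z^{-2}\ge1+2a^2+3a^4+4a^6\ge1-2a^2+9a^4$. Thus \eqref{form} is nonpositive on a subspace of codimension one. For $k=b^{-2}$ and $Z=0$, it is a positive multiple of
\[
\int_{1/2}^\infty\Big(\frac3{4b}-1\Big)b^{-4}\,db=\frac13 .
\]
This proves the first assertion.

The eigentensor has $k\not\equiv0$. By simplicity it is invariant under rotations and reflections, so $Z=l\,(a^2d\theta^2-ds^2)$ with $k$ and $l$ radial. Replacing $(k,l)$ by $(|k|,-|l|)$ does not decrease \eqref{form}, so we may take $k\ge0\ge l$. The equation
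\[
\Delta k+\big(16z^3-4|\na\log b|^2-\la\big)k=2|\na\log b|^2\,l
\]
then shows that $k>0$. Note that $\tr_\ga\vph=-2k$.

For large $s$ we have $\Delta|\vph|\ge\frac\la2|\vph|$, so $|\vph|(s')\le e^{-c(s'-s)}|\vph|(s)$ for $s'\ge s$. The divergence of $\vph$ is an $L^2$ one-form with eigenvalue $\la>0$ for $\Delta$, so it vanishes. This gives $(k+l)_s=O(|\vph|/s)$, and integrating from infinity gives $k+l=O(|\vph|/s)$. Hence $|\vph|\le Ck$. The function $k$ therefore solves a linear equation with bounded potential, and the Harnack inequality gives the last estimate.
\end{proof}

Fix $h_0=\zeta(s)\gs$, where $\zeta\not\equiv0$ is smooth, nonincreasing, compactly supported and constant near $0$. Since $k>0$, we have $\ip{h_0,\vph}>0$ in $L^2$. For small $\al>0$, let $S_\al(t)$ be the regular flow from $S+\al h_0$. We write $b_S$ for the sphere radius of $S$.

\begin{lem}\label{grow}
The flow $S_\al$ exists for all $t\ge0$. Put $\tau=\la^{-1}\log(1/\al)$. With constants independent of $\al$ and $t$:
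\begin{enumerate}
\item[(i)] $S_\al(t)$ has bounded geometry, and $0\le b_s\le1$;
\item[(ii)] $b\ge t-\tau-C$, and each disc centred at the tip has area at most $2\pi$ times the value of $b$ on its boundary;
\item[(iii)] $|\na^m(S_\al(t)-S)|\le C_m\al e^{\la t}$ for $t\le\tau$;
\item[(iv)] $|\na^m(S_\al(t)-S)|\le C_m\min(1,\al e^{\la t})\,e^{-c_mb_S}$ wherever $b_S\ge C(1+(t-\tau)_+)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: an invariant region.}
Put $\be=1/(2b)$ and $q=b_s/a$. The flow equations are
\[
a_t=a_{ss}+\frac{2a_sb_s}b,\qquad b_t=b_{ss}+\frac{a_sb_s}a+\frac{b_s^2-1}b,\qquad[\pa_t,\pa_s]=-\Big(\frac{a_{ss}}a+\frac{2b_{ss}}b\Big)\pa_s .
\]
They give
\begin{gather*}
\Box z=4a_s^2,\qquad\Box\be=4\be^3(1-a^2q^2),\qquad\big(\Box+2\tfrac{a_s}a\pa_s\big)a_s=-8a^2\be^2q^2a_s,\\
\big(\Box+2\tfrac{a_s}a\pa_s\big)(z^2-a_s)=8a^2a_s(\be^2q^2-a_s),\\
q_t-q_{ss}-3\tfrac{a_s}aq_s=4\be q\big[\be(1-a^2q^2)-a_sq\big].
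\end{gather*}
In particular $z$, $a_s$ and $q$ remain nonnegative. We claim that
\begin{equation}\label{cone}
f_1=\be-z\le0,\qquad f_2=z^2-a_s\le0,\qquad f_3=q-1\le0 .
\end{equation}
These inequalities hold initially. By Lemma \ref{tools}(i), the $f_j$ tend to zero at infinity on compact time intervals. Suppose that their overall maximum $\bar f$ at some time is positive. Then $\be\le z+\bar f$, $a_s\ge z^2-\bar f$ and $q\le1+\bar f$.
\begin{itemize}
\item If $f_1$ attains the maximum, then $\pa_sf_1=0$ gives $a\be^2q=aa_s$ at that point. Hence
\[
\Box f_1=4\be^{-1}\big(\be^4-(1+f_1)a_s^2\big)\le8\be(\be^2-a_s)_+\le C\bar f .
\]
\item If $f_2$ attains it, the point is not the tip, and $\be^2q^2-a_s\le C\bar f$.
\item If $f_3$ attains it, then $\be(1-a^2q^2)-a_sq\le\be z-a_s\le C\bar f$.
\end{itemize}
So $\bar f\,'\le C\bar f$ in the barrier sense, which proves \eqref{cone}.

By \eqref{cone} we have $b\ge\frac12$, $0\le b_s\le a\le1$ and $a\ge c\min(s,1)$. Since $a$ is nondecreasing in $s$, balls of radius $\varrho\le1$ have volume at least $c\varrho^4$. Applying Lemma \ref{noblow} at points of almost maximal curvature gives a uniform curvature bound. Long-time existence and (i) follow.

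\emph{Step 2: the linear phase.}
Solve \eqref{rdt} with $\bar g=S$ and $h(0)=\al h_0$. We use Lemma \ref{spec}, Duhamel's formula and parabolic smoothing. A continuity argument gives a small $\de_0>0$ such that
\[
h=\al e^{\la t}\ip{h_0,\vph}\vph+O(\al+\al^2e^{2\la t})
\]
in each Sobolev space, up to the time $\tau_0$ at which $\al e^{\la\tau_0}=\de_0$. Thus $\Ric$ and its derivatives are $O(\al e^{\la t})$ until time $\tau_0$. Since $\tau-\tau_0$ is a constant, (iii) follows. The DeTurck diffeomorphisms fix the tip, so we also have $b(0,t)\ge\frac12+c\de_0$ for $t\in[\tau_0-1,\tau_0]$.

\emph{Step 3: escape.}
Consider
\[
I(t)=b(0,t)-\int_0^\infty(a-b_s)\,ds=\lim_{s\to\infty}\Big(b-\int_0^sa\,ds\Big).
\]
Then $I(0)=\frac12$ and $I(t)\le b(0,t)=\min b$. By \eqref{cone} we have $b_s\le a$ and $a^2\le1-\frac1{2b}$. Hence \eqref{area} gives
\[
I'=2-2\int_0^\infty\frac{ab_s^2}{b^2}\,ds\ \ge\ 2-2\int_{b(0,t)}^\infty\Big(1-\frac1{2b}\Big)\frac{db}{b^2}\ =\ 2\Big(1-\frac1{2b(0,t)}\Big)^2 .
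\]
By Step 2, $I(\tau_0)\ge\frac12+c$. From then on $I'\ge2(1-\frac1{2I})^2$, so $I\ge t-\tau-C$. Moreover $\int_0^sa\,ds\le b-I\le b$. This proves (ii).

\emph{Step 4: decay.}
Since $\Box b\le0$ and $|\na b|\le1$, we have $\Box e^{-\mu b}\ge-\mu^2e^{-\mu b}$. Take $\mu^2=\la/2$. If $\de_0$ is small, then $\Box|\Ric|\le\frac\la2|\Ric|$ on $\{b\ge C\}$ for $t\le\tau_0$. The maximum principle gives $|\Ric|\le C\al e^{\la t-\mu b}$ for $t\le\tau_0$, and then $|\Ric|\le Ce^{C(t-\tau_0)-\mu b}$ for $t\ge\tau_0$. At a point as in (iv), integration in time shows that $b$ stays above $b_S/2$, and gives (iv) for $m=0$. Interpolation gives the remaining cases.
\end{proof}

\paragraph{Discs of small area.}
Once $b$ is bounded below, a disc of small area has almost no effect on the flow, however complicated its geometry.

\begin{lem}\label{remove}
Let $g$ be a regular flow on $M\times[0,1]$, with $g(0)=\cyl(0)$ on $D_2$ and outside a compact set. Let $\hat g_i$ be complete metrics on $M$, each of bounded geometry, with $b^{-1}+|\na\log b|\le C$ uniformly. Suppose that for some $\rho_i\to0$ we have $\Area_{\hat g_i}(D_{\rho_i})\to0$, and $\hat g_i-g(0)\to0$ in every $C^m$, uniformly outside $D_{\rho_i}$.

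Then for large $i$ the regular flow $\hat g_i(t)$ exists on $[0,1]$, and it converges smoothly to $g$ on compact subsets of $(M\setminus\{0\})\times[0,1]$. Moreover $\sup|\Rm_{\hat g_i(t)}|\to\sup|\Rm_{g(t)}|$, locally uniformly for $t>0$.
\end{lem}

\begin{proof}
By \eqref{beq}, the bound on $b^{-1}+|\na\log b|$ persists for a uniform time. By (F1) and Lemma \ref{noblow}, the flows exist at least that long.

Choose $t_i\to0$ with $\rho_i^2+\Area_{\hat g_i}(D_{\rho_i})=o(t_i)$. Rescale the flows and the coordinates $x$ parabolically, so that $t_i$ becomes $1$. Now $\na\log b\to0$ uniformly. The initial base metrics converge smoothly to $|dx|^2$ away from $0$, and $D_R$ has initial area $\pi R^2+o(1)$. Here and below, $R$ is large and fixed, and $o(1)$ refers to $i\to\infty$. By (F3) and Shi's local estimates, for large $i$,
\begin{equation}\label{outside}
|\na^m\Rm|\le C_mR^{-2-m}\qquad\text{on }\{|x|\ge R/2\}\times[0,1].
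\end{equation}
So $\pa D_R$ has total geodesic curvature $2\pi+O(R^{-2})+o(1)$ throughout. By \eqref{area}, at time $1$ we have
\begin{equation}\label{area1}
\Area(D_R)=\pi R^2+O(R^{-2})+o(1).
\end{equation}

Fix $x_0$ so far from $0$ that (F2) applies there with $r_0^2=t$, for all $t\in[\frac14,1]$. We claim that for each $\Lambda$ the curvature is uniformly bounded on $\{t\ge\frac12,\ d_t(x_0,\cdot)\le\Lambda\}$. If not, point selection as in \cite[10.1]{P1} gives points $(x_i,t_i')$, with $t'_i\ge\frac13$, at distance at most $\Lambda+1$ from $x_0$, with curvature $Q_i\to\infty$. They can be chosen so that $|\Rm|\le4Q_i$ on
\[
\big\{t_i'-\Lambda_iQ_i^{-1}\le t\le t_i',\quad d_t(x_0,\cdot)\le d_{t_i'}(x_0,x_i)+\Lambda_iQ_i^{-1/2}\big\},
\]
for some $\Lambda_i\to\infty$ slowly. By the distance distortion estimate \cite[Lemma 8.3(b)]{P1}, this set contains a backward parabolic neighbourhood of $(x_i,t_i')$ whose rescaled radius tends to infinity. This contradicts (F2) and Lemma \ref{noblow}. So after passing to a subsequence, the base surfaces at time $1$, based at $x_0$, converge smoothly to a complete surface $\Sigma$.

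To identify $\Sigma$, choose compactly supported $1$-Lipschitz maps from the initial base surfaces to $\R^2$ that converge smoothly to $x$ away from $0$. Let $\Phi_i$ be their bounded evolutions under $\Box\Phi_i=0$. Along a Ricci flow the heat equation does not increase the supremum of the gradient. Applying this to each linear combination of the components shows that $\Phi_i$ stays $1$-Lipschitz.

On $\{R\le|x|\le2R\}$, interior estimates give $|\na^m\pa_t^2\Phi_i|\le C_mR^{-3-m}$, while $\pa_t\Phi_i\to0$ at $t=0$. So on this annulus, at time $1$,
\[
|\na^m(\Phi_i-x)|\le C_mR^{-3-m}+o(1).
\]
Stokes' theorem and \eqref{area1} now give
\[
\int_{D_R}(1-\Jac\Phi_i)\le CR^{-2}+o(1),
\]
and the integrand is nonnegative. By \eqref{outside}, any fixed ball about $x_0$ lies in $D_R$ once $R$ is large. The limit of $\Phi_i(\cdot,1)$ is therefore a $1$-Lipschitz map $\Sigma\to\R^2$ with Jacobian one. It is a local isometry, and hence an isometry.

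The circle $\pa D_{2R}$ stays a bounded distance from $x_0$, so for large $i$ it bounds a disc inside the region of smooth convergence. That disc must be $D_{2R}$. Thus $\Phi_i(\cdot,1)$ embeds $D_{2R}$ almost isometrically, and the oscillation of $\log b$ on $D_{2R}$ is $o(1)$. Interpolate between $\Phi_i(\cdot,1)$ and the identity on $\{R\le|x|\le2R\}$, let $R=R_i\to\infty$ slowly, and undo the rescaling. We obtain diffeomorphisms, supported in discs shrinking to $0$, that carry $\hat g_i(t_i)$ to metrics whose difference from $g(t_i)$ tends uniformly to zero. Away from $0$ this convergence is smooth, by (F3). Lemma \ref{tools}(iii), applied from time $t_i$, completes the proof.
\end{proof}

\paragraph{Closing off a cusp.}
We now begin the proof of Proposition \ref{move}. Translate so that $p=0$, fix $i$, and write $\rho=\rho_i$. Everything will depend on one large parameter $\si$. Set
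\[
r=\sqrt\la/\si,\qquad B=\si^{0.6},\qquad R=\si^{0.85},\qquad d=\si^{0.95}.
\]
The relations that matter are
\begin{equation}\label{scales}
B\ll R\ll d\ll\si,\qquad\si\ll B^2,\qquad\si B\ll R^2,\qquad\si R\ll d^2 .
\end{equation}
Constants may depend on the fork and on $i$. They do not depend on $\si$, or on the parameters $\rho'$ and $\al$ introduced below. When we write $O(e^{-cB^2})$, and similarly with $R$ or $d$, we mean that each derivative obeys such a bound. Powers of $\si$ are absorbed by decreasing $c$.

Let $S^r=r^2S$ and $h^r=r^2h_0$. The positive eigenvalue of $S^r$ is $\si^2$, and we write $\vph^r$ for its unit eigentensor. From now on $s$ is the distance from the tip of $S^r$, regarded as a fixed coordinate.

Near $p$, the metric $g_i(0)$ has the form $ds^2+a^2d\theta^2+4\gs$ with $a_s/a=1/\rho$. We replace the far end of this cusp as follows.
\begin{itemize}
\item For $s\le5B$ use $S^r$.
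\item For $5B\le s\le6B$, use a cutoff to interpolate $\log a$ to $\log r$ and $\log b$ to $\log2$.
\item Over a further interval of length $\sqrt{\log\si}$, increase $a_s/a$ gradually from $0$ to $1/\rho$.
\end{itemize}
At this point $a$ is still $o(1)$, so we can continue with the original cusp. Identifying the new piece with a small disc about $p$ gives a metric $A_0$ on $M$. It agrees with $g_i(0)$ outside a disc that shrinks to $p$ as $\si\to\infty$. We call $\{s\le3B\}$ the \emph{cap} and $\{|x|\le B\}$ the \emph{core}. The core has diameter $O(B)$.

To obtain an approximate flow, temporarily replace $\{s\le B/2\}$ by a half-infinite tube with $a$ and $b$ constant, interpolating on $\{B/2\le s\le B\}$. Along the resulting end, all derivatives of $a_s/a$ and of $\log b$ tend uniformly to zero as $\si\to\infty$. Hence so does the defect of
\[
\big(1+2t(a_s/a)^2\big)(ds^2+a^2d\theta^2)+(b^2-2t)\gs .
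\]
By Lemma \ref{tools}(i), this family is close to $g_i(t)$ deep in the original cusp, and we join the two there with a cutoff. Lemma \ref{tools}(ii) gives a regular flow $\hat A(t)$, $t\in[0,1]$, with curvature bounds independent of $\si$. It converges to $g_i(t)$ away from $p$.

By Lemma \ref{tools}(i) again, $\hat A=S^r+O(e^{-cB^2})$ on $\{2B\le s\le4B\}$. Let $\bar g_1(t)$ be $S^r$ on the cap and $\hat A(t)$ beyond $s=4B$, interpolated in between. Then $\bar g_1(0)=A_0$, and the defect of $\bar g_1$ is compactly supported and $O(e^{-cB^2})$.

\paragraph{Balancing the tip.}
We will twice need to correct an approximate flow while keeping the tip in place. Put $\varrho=(|x|-B)_+$. Call a complete family $\bar g(t)$, $t\in[0,1]$, a \emph{background} if:
\begin{itemize}
\item $\bar g=S^r+O(e^{-cB^2})$ on the cap;
\item off $\{s<1\}$, the curvature, the defect and their derivatives are bounded, except possibly on one disc $D_2(p')$ with $|p'|=d$, on which $\bar g$ is a copy of $G_{\rho'}$ centred at $p'$;
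\item $|\na\varrho|^2\le1+\si^{-2}$ and $\|e^{-\varrho}\|\le\si^C$.
\end{itemize}
Here $\|\cdot\|$ is the $L^2$ norm of $\bar g(t)$. The family $\bar g_1$ is a background.

If the cusp at $p'$ is absent, put $\om=1+t$. Otherwise put $\om=t+\rho'^2+\epsilon_0\psi^2$, where $\psi$ is a fixed cutoff that vanishes on $D_1(p')$ and equals $1$ off $D_2(p')$. By \eqref{cuspcurv} and Lemma \ref{cusp}, the zeroth order terms in our equations are bounded off $\{s<1\}$ by $C+C_0/\om$, where $C_0$ is absolute. Fix $N=2C_0+3$, and then fix $\epsilon_0>0$ so small that
\begin{equation}\label{omega}
N^2|\na\om|^2\le\om,\qquad\Box\,\om^N\ge\tfrac N2\om^{N-1}.
\end{equation}

Let $\chi$ be a cutoff that equals $1$ on $\{s\le B\}$ and is supported in $\{s\le2B\}$, with $\sqrt{1-\chi^2}$ smooth. Put $\tilde\vph=\chi\vph^r$. Then $\Delta_L\tilde\vph=\si^2\tilde\vph+O(e^{-cB^2})$. Split a tensor $u$ using $\chi^2+(1-\chi^2)=1$, and apply Lemma \ref{spec} to $\chi u$. If we first set aside a fraction $2\si^{-2}$ of the quadratic form, we find that
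\begin{equation}\label{gap}
\int\ip{Lu,u}\le\si^2\ip{u,\tilde\vph}^2-\si^{-2}\|\na u\|^2+\int\Big(C+\frac{C_0}\om\Big)|u|^2 .
\end{equation}
For this it is enough that $\bar g$ be within $\si^{-3}$ of $S^r$ on the cap, in the $C^2$ norm at scale $r$, since the resulting error is at most $C\si^{-3}(\|\na u\|^2+\si^2\|u\|^2)$. Consequently, if $(\pa_t-\Delta_L)h=f$ and $u=e^\xi h$ with $\xi$ Lipschitz, then
\begin{equation}\label{energy}
\frac12\frac d{dt}\|u\|^2\le\si^2\ip{u,\tilde\vph}^2-\si^{-2}\|\na u\|^2+\int\Big(\xi_t+|\na\xi|^2+C+\frac{C_0}\om\Big)|u|^2+\ip{e^\xi f,u}.
\end{equation}

Let $|h|_X$ be the supremum over space-time of $\om^{-N}$ times the local parabolic $C^{2,1/2}$ norm of $h$ at scale $r\sqrt\om$. Define $|f|_Y$ in the same way, using $\om^{1-N}$ and $C^{0,1/2}$.

\begin{lem}\label{bal}
Let $\bar g$ be a background with $|E|_Y\le e^{-\si}$. For large $\si$, there is a solution $h$ of \eqref{rdt} on $[0,1]$ and a number $\al$ such that
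\[
h(0)=\al h^r,\qquad\ip{h(1),\tilde\vph}=0,\qquad|h|_X+|\al|\le\si^C|E|_Y .
\]
Suppose further that $\hat h$ vanishes at $t=0$ and on the cap, has $|\hat h|_X\le e^{-\si}$, and solves \eqref{rdt} up to an error $E'$. Then $|h-\hat h|_X\le\si^C|E'|_Y$.
\end{lem}

\begin{proof}
First consider $(\pa_t-\Delta_L)h=f$, with the same conditions at $t=0$ and $t=1$. Take $\xi=-(N-1)\log\om-\varrho$ and $u=e^\xi h$. By \eqref{omega}, the coefficient of $|u|^2$ in \eqref{energy} is bounded above. Also $\|e^\xi f\|\le\si^C|f|_Y$. The amplitude $\Pi=\ip{h,\tilde\vph}$ satisfies
\[
|\Pi'-\si^2\Pi|\le C\|e^\xi f\|+Ce^{-cB^2}\|u\|,\qquad\Pi(1)=0 .
\]
Integrating backwards in time gives
\[
\sup|\Pi|\le\si^C|f|_Y+Ce^{-cB^2}\sup\|u\| .
\]
Since $\ip{h_0,\vph}>0$, we have $\|u(0)\|\le C|\Pi(0)|$. So \eqref{energy} and Gronwall's inequality give $\sup\|u\|\le C\si\sup|\Pi|+\si^C|f|_Y$. Together these bound $\sup\|u\|+|\al|$ by $\si^C|f|_Y$.

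Local estimates at scale $r$ now bound $|h|$ by $\si^C|f|_Y$ on $\{s\le2\}$. Off $\{s<1\}$ we have $\Box|h|\le(C+C_0/\om)|h|+|f|$, so by \eqref{omega} the function $\si^C|f|_Ye^{Ct}\om^N$ is a barrier. Schauder estimates then give
\[
|h|_X+|\al|\le\si^C|f|_Y .
\]
For each $\al$ the initial value problem has a unique bounded solution, and $\Pi(1)$ is affine in $\al$. The estimate with $f=0$ shows that its slope is nonzero. Hence the linear problem is uniquely solvable.

Finally, for small $h_1$ and $h_2$,
\[
|Q(h_1)-Q(h_2)|_Y\le C\si^2(|h_1|_X+|h_2|_X)|h_1-h_2|_X .
\]
Both assertions now follow from the contraction mapping principle.
\end{proof}

In our applications the errors are exponentially small with all derivatives, and they vanish on $D_2(p')$. Schauder estimates then give the corresponding bounds on higher derivatives away from that disc, and show that the resulting Ricci flows are regular.

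Applying Lemma \ref{bal} to $\bar g_1$ gives a regular Ricci flow $A=\bar g_1+O(e^{-cB^2})$ on $M\times[0,1]$, whose initial metric is $A_0$ plus a multiple of $h^r$. It is itself a background, with $E=0$. It has bounded geometry at scale $r$, and $|\na\log b|\le C$ off $\{s<1\}$. By Lemma \ref{tools}(i),
\begin{equation}\label{Afar}
A=\cyl+O(e^{-c|x|^2})\qquad\text{for }|x|\ge B .
\end{equation}

\paragraph{The influence of a distant cusp.}
Choose $p'$ with $|p'|=d$, and write $y=|x-p'|$. We show that if there is a cusp at $p'$, then the tip must start definitely larger in order to stay balanced.

\begin{lem}\label{signal}
For large $\si$ and every $\rho'\le\frac14$, there is a regular flow on $(M\setminus\{p'\})\times[0,1]$ with the following properties. Its initial metric is $G_{\rho'}(0)$, centred at $p'$, on $D_2(p')$, and is $A(0)+\al h^r$ elsewhere, where
\[
e^{-2\si d}\le\al\le e^{-cR^2}.
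\]
On $\{|x|\le d/2\}$ it equals $A+O(e^{-cR^2})$.
\end{lem}

\begin{proof}
\emph{Step 1: the flow.}
Let $G$ be $G_{\rho'}$ centred at $p'$, and put $w=e^v-1$. Take a cutoff $\chi_1$ that equals $1$ for $y\le R/4$ and $0$ for $y\ge R/2$. By \eqref{vup} and \eqref{Afar}, the family $\bar g_2=\chi_1G+(1-\chi_1)A$ is a background with defect $O(e^{-cR^2})$. Lemma \ref{bal} provides $h$ and $\al$, and proves everything except the lower bound on $\al$.

Take a cutoff $\chi_2$ that equals $1$ for $y\le d/4$ and $0$ for $y\ge d/2$. Put
\[
\hat h=\chi_2(1-\chi_1)\,w\,|dx|^2 .
\]
The DeTurck field of one metric relative to another vanishes if they are products of conformally related surface metrics with the same sphere. So $G$ solves the Ricci--DeTurck equation with reference metric $\chi_1G+(1-\chi_1)\cyl$. By \eqref{vup} and \eqref{Afar}, $\hat h$ therefore solves \eqref{rdt} up to an error $O(e^{-cd^2})$. The second part of Lemma \ref{bal} gives
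\[
h=w|dx|^2+O(e^{-cd^2})\qquad\text{for }R\le y\le R+1 .
\]

\emph{Step 2: replacing the cusp by a positive source.}
Let $\eta(y)$ be a smooth nondecreasing function that equals $0$ for $y\le R$ and $1$ for $y\ge R+1$. On all of $M$ define
\[
H=\eta h+\Big(\int_y^\infty\eta'w\Big)|dx|^2,\qquad F=\int_y^\infty\eta'w_t\ -\ \eta'w_y .
\]
Then $H(0)=\al h^r$. By Lemma \ref{cusp}, $F\ge0$, and $F$ is supported in $\{y\le R+1\}$. For the Euclidean Laplacian we have
\[
(\pa_t-\Delta)\Big(\eta w+\int_y^\infty\eta'w\Big)=F+\eta(\pa_t-\Delta)w,
\]
and $(\pa_t-\Delta)w=-w\Delta v-e^v|\na v|^2$ is quadratic in $v$. From now on all operators and norms are those of $A$. We obtain
\[
(\pa_t-\Delta_L)H=F|dx|^2+\mathcal N .
\]
For $y\ge R+1$ we have $\mathcal N=Q(H)$, so $|\mathcal N|\le e^{-cR^2}(|H|+|\na H|)$. For $y\le R+1$, \eqref{vup} and \eqref{scales} give
\[
F\le Ce^{\si^2t-\si(R-2)},\qquad|\mathcal N|\le e^{-cR^2}e^{\si^2t-\si(R-2)} .
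\]

Apply \eqref{energy} to $u=e^\xi H$, with $\xi=-\si^2t-\si\varrho$. The quantity $\xi_t+|\na\xi|^2$ equals $-\si^2$ on the core, where it absorbs the term $\si^2\ip{u,\tilde\vph}^2$. Elsewhere it is bounded above. Since $\varrho\ge d-R-1-B$ on $\{y\le R+1\}$, and $\si B\ll R^2$,
\[
\|e^\xi F\|\le e^{-\si d+C\si B},\qquad\|e^\xi\mathcal N\|\le e^{-cR^2}\big(\|u\|+\|\na u\|+e^{-\si d}\big).
\]
Gronwall's inequality bounds $\sup\|u\|$ and $(\int\|\na u\|^2dt)^{1/2}$ by $\si^C(|\al|+e^{-\si d+C\si B})$. Hence
\begin{equation}\label{Nsmall}
\int_0^1\|e^\xi\mathcal N\|\,dt\le e^{-cR^2}\big(|\al|+e^{-\si d}\big).
\end{equation}

\emph{Step 3: the adjoint solution.}
Let $t_1>0$ be a small constant, independent of $\si$. Let $\Psi$ be the bounded solution on $[0,t_1]$ of the adjoint of $\pa_t-\Delta_L$, with $\Psi(t_1)=e^{-\si^2t_1}\tilde\vph$. In an orthonormal frame evolving by Uhlenbeck's trick, the equation is
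\[
-\pa_t\Psi=L\Psi-\mathrm{scal}\cdot\Psi .
\]
Use \eqref{energy} backwards in time with the weight $-\xi$, first truncating $\varrho$. This gives
\begin{equation}\label{Psiup}
\|e^{-\xi}\Psi\|\le C .
\end{equation}
Applied to $\Psi-e^{-\si^2t}\tilde\vph$, and followed by local estimates, the same inequality gives
\begin{equation}\label{Psitip}
|\Psi-e^{-\si^2t}\vph^r|\le e^{-\si^2t-cB^2}\qquad\text{on }\{s\le2\}.
\end{equation}

Put $\Theta=-\tr_\ga\Psi$. Lemma \ref{spec} gives $-\tr_\ga\vph^r\ge e^{-C\si}$ on $\{s\le2\}$, and $\si\ll B^2$. So on $\{s\le2\}$ we have
\[
\Theta\ge c_1|\Psi|\qquad\text{and}\qquad\Theta\ge e^{-\si^2t-C\si}
\]
for some $c_1>0$. The first inequality also holds everywhere at $t=t_1$.

The tensor $\ga$ is constant in the evolving frame and parallel in base directions. In fibre directions, any invariant tensor $T$ satisfies $|\na T|\le C|\na\log b|\,|T|$. So off $\{s<1\}$,
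\[
|(\pa_t+\Delta)\Theta|\le C|\Psi|,\qquad-(\pa_t+\Delta)|\Psi|\le C|\Psi| .
\]
For a suitable constant $C'$, the function $\Theta-(c_1-C'(t_1-t))|\Psi|$ is therefore a supersolution of $-\pa_t-\Delta$ there. With $t_1\le c_1/(2C')$, the maximum principle gives
\begin{equation}\label{pos}
\Theta\ge\tfrac12c_1|\Psi|\qquad\text{on }M\times[0,t_1].
\end{equation}

It follows that $|(\pa_t+\Delta)\Theta|\le C\Theta$ off $\{s<1\}$. We can join $\{s=2\}$ to any point of $\{|x|=B\}$ by $O(\si B)$ steps of length $r$, each taking time $r^2$. The parabolic Harnack inequality at scale $r$ then gives $\Theta\ge e^{-\si^2t-C\si B}$ on $\{|x|=B\}$, for $t\le t_1/2$.

On $\{|x|\ge B\}$, by \eqref{Afar}, the function $e^{-\si^2t-(\si+1)|x|}-e^{-\si^2t_1/2}$ is a subsolution of $-\pa_t-\Delta$. It is negative at $t=t_1/2$ and near infinity. Comparing it with $e^{C\si B}e^{-Ct}\Theta$, we obtain
\begin{equation}\label{Thlow}
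\Theta\ge e^{-\si^2t-\si|x|-C\si B}\qquad\text{for }B\le|x|\le d,\quad t\le R/\si .
\end{equation}

\emph{Step 4: the pairing.}
By the definition of $\Psi$,
\[
\al\ip{h^r,\Psi(0)}=\ip{H,\Psi}(t_1)-\int_0^{t_1}\ip{F|dx|^2,\Psi}\,dt-\int_0^{t_1}\ip{\mathcal N,\Psi}\,dt .
\]
By \eqref{Psitip}, the coefficient of $\al$ lies between $\si^{-C}$ and $C$. The first term on the right has size at most $e^{-\si^2t_1}$. By \eqref{Nsmall} and \eqref{Psiup}, the last has size at most $Ce^{-cR^2}(|\al|+e^{-\si d})$.

By \eqref{Afar} and \eqref{pos}, the middle term, including its sign, is at least $\frac12\iint F\Theta$. Restrict this integral to $t\le t_R=R/(2\si)$, and to the unit disc in $\{y\le R\}$ that is nearest the origin. On that disc, \eqref{vlow} gives
\[
\int_0^{t_R}F\,dt\ge v(R+1,t_R)\ge e^{-\si R/2-C\si},
\]
while \eqref{Thlow} gives $\Theta\ge e^{-\si R/2-\si(d-R)-C\si B}$. Hence
\[
\iint F\Theta\ge e^{-\si d-C\si B}.
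\]
Since $\si B\ll R^2$ and $d\ll\si$, this dominates the errors. We conclude that $\al\ge e^{-\si d-C\si B}\ge e^{-2\si d}$.
\end{proof}

\paragraph{Releasing the tip.}
If the cusp at $p'$ is absent, the same value of $\al$ makes the tip retract almost at once.

\begin{lem}\label{release}
Let $\si$ be large and $e^{-2\si d}\le\al\le e^{-cR^2}$. Then the regular flow from $A(0)+\al h^r$ exists up to a time $t_*\le3d/\si$, and equals $A+O(e^{-cB^2})$ off $\{s\le B\}$. At time $t_*$ the disc $\{s\le B\}$ has area at most $CB/\si$, and on it $b\ge\frac12$ and $|\na\log b|\le2$.
\end{lem}

\begin{proof}
Put $S^r_\al(t)=r^2S_\al(t/r^2)$, and define
\[
\tau=\si^{-2}\log(1/\al),\qquad\tau'=\tau-10\si^{-2}\log\si,\qquad t_*=\tau+2r .
\]
Then $0<\tau'<t_*\le3d/\si$. Consider
\[
\bar g=A+\chi\,(S^r_\al-S^r),\qquad t\in[0,t_*].
\]
We claim that its defect is $O(e^{-cB^2})\min(1,\al e^{\si^2t})$. On $\{B\le s\le2B\}$ this follows from Lemma \ref{grow}(iv). On $\{s\le B\}$, write $k_1=S^r_\al-S^r$ and $k_2=A-S^r$. Then
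\[
\tfrac12E=\Ric(S^r+k_1+k_2)-\Ric(S^r+k_1)-\Ric(S^r+k_2)+\Ric(S^r).
\]
For $t\le\tau'$ this is bounded by $\si^C\|k_1\|_{C^2}\|k_2\|_{C^2}$, and Lemma \ref{grow}(iii) applies. The interval $[\tau',t_*]$ has length at most $3r$, and the curvature is $O(\si^2)$. So during it the $C^m$ norms defined by $S^r_\al$ change by a factor of at most $e^{C_m\si}$. Since $\si\ll B^2$, the tensor $k_2$ is still $O(e^{-cB^2})$ when measured in $S^r_\al$. As $\al e^{\si^2t}\ge\si^{-10}$ on this interval, the claim follows. We also see that $\bar g$ has bounded geometry at scale $r$.

Solve \eqref{rdt} with $h(0)=0$. While the $C^2$ norm of $h$ at scale $r$ is below $\si^{-10}$, we have $|Q(h)|\le C\si^{-8}(|h|+|\na h|)$, which can be absorbed in the energy estimate. On $[0,\tau']$, the family $\bar g$ is close enough to $S^r$ on the cap for \eqref{gap} to hold. So there
\[
\frac d{dt}\|h\|\le(\si^2+C)\|h\|+e^{-cB^2}\al e^{\si^2t},
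\]
which gives $\|h\|\le e^{-cB^2}$. On $[\tau',t_*]$ we have $\frac d{dt}\|h\|\le C\si^2\|h\|+e^{-cB^2}$, which loses only a factor $e^{C\si}$.

Parabolic estimates at scale $r$ now give $h=O(e^{-cB^2})$. This improves the assumed bound, so the solution exists up to $t_*$. The associated Ricci flow is then $\bar g+O(e^{-cB^2})$. By Lemma \ref{grow}(i) and (ii), the metric $S^r_\al(t_*)$ has $b\ge1$ and $|\na b|\le1$, and gives $\{s\le B\}$ area at most $CrB$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
Choose $\rho'_j\to0$ so that the numbers $\al_j$ given by Lemma \ref{signal} converge, say to $\al$. Let $g'_j$ be the corresponding flows, and let $g'$ be the regular flow from $A(0)+\al h^r$. Provided that $g'$ exists on $[0,1]$, the flows $(g',g'_j)$ form a fork at $p'$.

As $\si\to\infty$ we have $|p'|\to\infty$, and $g'_j\to g_i$ on $\Omega'$, uniformly in $j$. The curvature of $g'_j(t)$ at the tip is at least $c\si^2$ for all $t$. So (b) and (c) hold for large $\si$.

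Lemma \ref{release} applies to $g'$, and $t_*\to0$ as $\si\to\infty$. Off $\{s\le B\}$, the difference $g'(t)-A_0$ therefore tends to zero in every $C^m$, uniformly for $t\le t_*$. On the part of $D_{\rho_i}$ outside $\{s\le B\}$, the metric $A_0$ has $b\ge2$ and $|\na\log b|=o(1)$, and its area is at most $C\rho_i^2+o(1)$ with $C$ absolute. Outside $D_{\rho_i}$ it equals $g_i(0)$.

Now let $i\to\infty$, with any choice of $\si$ that is large enough in terms of $i$. The metrics $g'(t_*)$ then satisfy the hypotheses of Lemma \ref{remove}. Hence for all large $i$, and all $\si$ large in terms of $i$, the flow $g'$ exists on $[0,1]$ and satisfies (a).
\end{proof}

\begin{rem}
The breathers of \cite{Tbr} come from the principle that a symmetry of the initial metric is inherited by the flow, which is a consequence of uniqueness. For general complete flows this principle is false. The product $g^-(t)\oplus g^+(t)$ on $M\times M$ is a complete Ricci flow whose initial metric is invariant under exchanging the factors, but no later metric is.
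\end{rem}

\begin{rem}
Together with \cite{Tuniq}, Theorem \ref{main} settles the uniqueness problem in every dimension except three. Our method says nothing there, since it rests on an unstable Ricci-flat metric and Ricci-flat three-manifolds are flat. We also do not decide whether uniqueness holds in dimension four when \emph{both} flows have bounded curvature at each positive time.
\end{rem}

\end{document}
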